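# Large systoles in every signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let sys(g,n) be the largest systole of a complete finite-area hyperbolic surface of genus g with n cusps. We prove that sys(g,n) ≥ min{(4/3) log g, 4 log(g/n)} − C for all g ≥ 2 and n ≥ 0. In particular, the Buser–Sarnak bound (4/3) log g − C holds in every genus. When g^{2/3} = o(n) and n = o(g), we show that sys(g,n) = 4 log(12g/n) + o(1). We also prove that sys(g,0) < sys(g,1) < … < sys(g,10) for large g.

## 1. Introduction

Surfaces are connected and orientable. Constants, including those implied by O(·) and ≪, are absolute.

### Previous results

Balacheff, Makover and Parlier [BMP] proved that

1. sys(g,n) < sys(g,n+1) for n ≤ 2;
2. sys(g,n) ≥ U log(g/(n+1)) for g ≥ 2, where U > 0 is an unspecified constant of Buser and Sarnak.

For closed surfaces, Buser and Sarnak [BS] obtained sys(g,0) ≥ (4/3) log g − C along a sparse sequence of genera. For *every* large genus, the coefficient 19/120 was obtained by Katz and Sabourau [KS], and 2/9 by Liu and Petri [LP]. The best previous bound we know of is due to Cai [Cai]:

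$$\operatorname{sys}(g,0)\ge \log g-12\log\log g .$$

Inserting this into the proof of [BMP, Proposition 2] gives, for large g,

$$\operatorname{sys}(g,n)\ge \min\{\log g-12\log\log g,\ 2\log (g/n)\}. \tag{1}$$

In the other direction, Schmutz Schaller [Sc94] (see also [Ad]) proved that for n ≥ 2 and (g,n) ≠ (0,3),

$$\operatorname{sys}(g,n)\le 4\operatorname{arccosh}\frac{6g-6+3n}{n}. \tag{2}$$

Equality holds for the special signatures of the principal congruence subgroups of PSL₂(ℤ), and hence for their covers unramified at the cusps (compare [AM]).

### New results

**Theorem 1.** There is a constant C such that for all g ≥ 2 and n ≥ 0,

$$\operatorname{sys}(g,n)\ \ge\ \min\Big\{\frac43\log g,\ 4\log\frac gn\Big\}-C,$$

where the second term is +∞ if n = 0. In particular, sys(g,0) ≥ (4/3) log g − C in every genus.

This raises the coefficients 1 and 2 in (1) to 4/3 and 4. By (2), it is optimal up to an additive constant for g^{2/3} ≤ n ≤ g. Inside that range we also find the constant term.

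**Theorem 2.** For g ≥ 2 and g^{2/3} ≤ n ≤ g,

$$\operatorname{sys}(g,n)=4\log\frac{12g}{n}+O\Big(\frac ng+\frac{g^2}{n^3}\Big).$$

For large genus we also extend the first part of the theorem of [BMP].

**Theorem 3.** For all sufficiently large g, sys(g,n) < sys(g,n+1) for 0 ≤ n ≤ 9.

Theorems 1 and 2 follow from the next two statements.

**Theorem 4.** There is a constant K with the following property. Let N ≥ 6 be an integer, and suppose that

$$n\ge KN^2\qquad\text{and}\qquad 6(2g-2+n)\ge Nn+KN^3 .$$

Then PSL₂(ℤ) has a torsion-free subgroup whose quotient surface has signature exactly (g,n) and systole at least 4 arccosh(N/2).

**Proposition 5.** There is a constant C such that sys(g,m) ≥ sys(g,n) − C whenever g ≥ 2 and 0 ≤ m ≤ n.

We do not prove that the coefficient 4/3 is optimal. Schmutz Schaller [Sc98] conjectured that sys(g,0) ≤ (4/3) log g + O(1). By Proposition 5, this would make Theorem 1 sharp up to an additive constant for all n ≤ g. A proof of the conjecture is announced in [BeM], but we do not use it: Proposition 3.3 of that preprint, applied with f(x) = 0.9 log x, would contradict the examples of [BS].

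### Method and credit

We glue a bounded number of covers of congruence surfaces of *different* levels, with no loss in the systole bound. A theorem of Hua shows that the levels can be chosen to give any prescribed large Euler characteristic.

The description of surfaces by cubic graphs follows Brooks and Makover [BrM]. It was used to construct large systoles in [PW] and [LP]. Cutting and reconnecting edges is a standard device for graphs of large girth, and other cut-and-paste inequalities for systoles appear in [AM]. Proposition 5 is an additive version of Brooks's comparison theorem [Br], and like that theorem it rests on the Ahlfors–Schwarz lemma. The proof of Theorem 3 refines the puncturing argument of [BMP].

## 2. Gluing congruence covers

### The dictionary

A *cubic ribbon graph* is a finite connected trivalent graph, with multiple edges allowed, together with a cyclic order at each vertex. Put

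$$L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

The group PSL₂(ℤ) acts transitively on the right on the oriented edges. Here L continues by a left turn, R continues by a right turn, and S sends an oriented edge e to its reverse ē. The stabilizer Γ of an oriented edge is torsion-free, and every torsion-free subgroup of finite index arises in this way. The surface Γ\ℍ is obtained by gluing ideal triangles, one for each vertex, with zero shear.

We use the following standard facts (see [BrM], [PW]).

- The surface has −χ equal to half the number of vertices.
- Its cusps correspond to the *faces* of the graph, that is, the orbits of L.
- Nontrivial free homotopy classes correspond to closed non-backtracking walks. The turns of such a walk spell a cyclic word W in L and R. The class is peripheral if W uses only one letter. Otherwise its geodesic has length ℓ given by 2 cosh(ℓ/2) = tr W.

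Thus ℓ ≥ 4 arccosh(N/2) is equivalent to tr W ≥ N² − 2. Since L, R ≥ I entrywise,

$$\text{deleting letters from a word cannot increase its trace.}\tag{3}$$

### Blocks

For N ≥ 3 let Y_N = Γ(N)\ℍ, where Γ(N) is the principal congruence subgroup of PSL₂(ℤ). A *block of level N* is the ribbon graph of a finite connected cover of Y_N.

**Lemma 6.** Let ε be an oriented edge in a block of level N′ ≥ N ≥ 3. Let W be the nonempty word of a non-backtracking walk starting with ε.

(a) If the walk ends with ε, then either tr W ≥ N² − 2, or W = L^m or R^m with m ≥ N.

(b) If the walk ends with ε̄, then W ≥ N·I entrywise. In particular, ε and ε̄ lie in different faces.

*Proof.* Since Γ(N′) is normal, it contains the stabilizer of ε.

In case (a), W ≡ ±I mod N′. A matrix of SL₂(ℤ) congruent to I mod N′ has trace congruent to 2 mod N′², as one sees by expanding its determinant. If W uses both letters then tr W > 2, so tr W ≥ N′² − 2. Otherwise W is a power of one letter, with exponent divisible by N′.

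In case (b), W ≡ ±S mod N′. The diagonal entries of W are positive and divisible by N′, and the other entries are nonnegative. ∎

### The construction

For j ≥ 1, let H_j be the planar cubic graph obtained from a cycle of length 2j by doubling every other edge. Thus H₁ is the theta graph. The graph H_j has 2j vertices, 3j edges and j+2 faces. Since it is planar and has no bridge,

$$\text{no face of } H_j \text{ contains both orientations of an edge.}\tag{4}$$

To *insert* a block into an edge e of H_j, cut one edge of the block at its midpoint and cut e at an interior point. Then join the two loose ends of the block to the two loose ends of e, one to each. No vertex is created, and all cyclic orders are retained. Several blocks can be inserted in series into the same edge.

**Proposition 7.** Let B₁,…,B_k be blocks of levels at least N ≥ 3. Suppose the surface of B_i has Euler characteristic −A_i and n_i cusps. Let 1 ≤ j ≤ k/3, and insert the blocks into H_j so that every edge receives at least one. The resulting surface X satisfies

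$$-\chi(X)=j+\sum_i A_i,\qquad \#\{\text{cusps of }X\}=j+2+\sum_i(n_i-2),$$

and sys(X) ≥ 4 arccosh(N/2).

*Proof.* Counting vertices gives the Euler characteristic.

By Lemma 6(b), the cut edge of B_i lies on two distinct faces. The other n_i − 2 faces of B_i are unchanged. A left-turning walk that enters B_i follows one of the two cut faces and leaves by the other loose end. Hence the new graph is connected, and its remaining faces correspond bijectively to those of H_j. This gives the number of cusps.

Now take a closed non-backtracking walk whose word W uses both letters. We must show that tr W ≥ N² − 2. If the walk stays in one block, this is Lemma 6(a).

Otherwise the walk consists of visits to blocks and turns at vertices of H_j. Call a visit a *passage* if it enters and leaves by different loose ends, and a *return* if it uses the same end twice. Lemma 6(a) applies to the word of a passage, and Lemma 6(b) to the word of a return. By (3), we may assume that every passage has word L^m or R^m with m ≥ N.

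*Case 1: there are at least two returns.* Let W₁ and W₂ be the words of two of them. Then tr W ≥ tr(W₁W₂) ≥ 2N².

*Case 2: there is exactly one return.* Write W = W₁V cyclically, where W₁ is the word of the return. Ignoring passages, the part of the walk with word V is a non-backtracking walk in H_j from some oriented edge e to ē.

By (4), applied to this walk and to its reverse, it makes both a left and a right turn. It also traverses at least one complete edge of H_j, so V contains a passage. Thus tr V ≥ tr(L^N R) = tr(R^N L) = N + 2. Since W₁ ≥ N·I, we get tr W ≥ N(N+2).

*Case 3: there is no return.* If there are passages of both kinds L^m and R^m, then tr W ≥ tr(L^N R^N) = N² + 2. Otherwise, reversing the walk if necessary, every passage is a power of L.

Ignoring passages gives a closed non-backtracking walk in H_j. It has at least one right turn, because W uses both letters. We claim that it has at least two.

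Suppose its only right turn is at a vertex u, from the incoming edge a to the outgoing edge b. Let c be the third edge at u, oriented outward. The turns c̄ → b and a → c are left turns. So c̄, b, …, a, c is a left-turning walk, contradicting (4).

Every turn in H_j is followed by a passage. Hence (3) gives

$$\operatorname{tr}W\ge \operatorname{tr}(RL^NRL^N)=(N+2)^2-2. \qquad∎$$

## 3. An additive lemma

Let ν_N be the number of cusps of Y_N, and let a_N = −χ(Y_N). For N ≥ 3 the classical formulas are

$$\nu_N=\frac{N^2}{2}\prod_{p\mid N}(1-p^{-2}),\qquad a_N=\frac{N\nu_N}{6}. \tag{5}$$

In particular a_p = (p³ − p)/12 for odd primes p. Since a_N = 2·genus(Y_N) − 2 + ν_N, we have a_N ≡ ν_N mod 2, and Y_N has positive genus for N ≥ 6.

We use two classical theorems.

**Hua's theorem** [Hua, Chapter VII, Theorem 11]. Let f(x) = (x³ − x)/6, and let r(m) be the number of solutions in primes of f(p₁) + … + f(p₉) = m. Then

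$$r(m)\ll \frac{m^2}{(\log m)^9}\qquad(m\ge2). \tag{6}$$

Hua proves an asymptotic formula for integer-valued polynomials, valid for cubics in at least nine variables. Its singular series is bounded uniformly in m, which gives (6). We need only this upper bound, so no local solubility condition arises.

**Kneser's theorem** [Na, Chapter 4]. Let D be a nonempty subset of a finite abelian group. Let G₀ be the stabilizer of the t-fold sumset tD. Then |tD| ≥ t|D| − (t−1)|G₀|.

**Lemma 8.** There are constants k and P₀ ≥ 5 with the following property. For every P ≥ P₀, every integer q with 1 ≤ q ≤ P³, and every integer A, there are primes p₁,…,p_k ∈ [P,2P], not necessarily distinct, and an integer j with 1 ≤ j ≤ k/3, such that

$$A\equiv j+a_{p_1}+\dots+a_{p_k}\pmod q .$$

*Proof.* For large P there are ≫ (P/log P)⁹ ordered 9-tuples of primes in [P,2P]. The corresponding sums a_{p₁} + … + a_{p₉} are integers in [P³/2, 6P³]. By (6), each value occurs ≪ P⁶/(log P)⁹ times. So there are ≫ P³ distinct values.

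A residue class mod q contains at most 7P³/q of these values. Their image D in ℤ/qℤ therefore satisfies |D| ≥ δq, for an absolute constant δ > 0.

Put t = ⌈2/δ⌉, and let G₀ be the stabilizer of tD. Kneser's theorem gives q ≥ 2q − t|G₀|, so G₀ has index at most t. Hence 1,…,t represent all cosets of G₀. Since tD is a nonempty union of cosets, A − j ∈ tD for some j with 1 ≤ j ≤ t. Take k = 9t. ∎

## 4. Proof of Theorem 4

We use Husemoller's theorem [Hus] (see also [EKS]). Assign a partition of m to each of finitely many points of a closed orientable surface of positive genus. Suppose that the sum over these points of m − (number of parts) is even. Then there is a connected branched cover of degree m, unbranched elsewhere, with these local degrees.

Apply this to the compactification of Y_N, where N ≥ 6. It shows that Y_N has a connected cover of degree m with exactly c cusps whenever

$$\nu_N\le c\le m\nu_N\qquad\text{and}\qquad c\equiv m\nu_N \pmod 2. \tag{7}$$

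Let A = 2g − 2 + n. Apply Lemma 8 with P = max(N,P₀) and q = a_N ≤ P³. With the resulting p₁,…,p_k and j, put

$$E=j+\sum_{i=1}^k a_{p_i},\qquad F=j+\sum_{i=1}^k(\nu_{p_i}-2).$$

Then E ≡ F mod 2. There is an absolute constant C₁ with 0 ≤ E ≤ C₁N³ and 0 ≤ F ≤ C₁N². Take K = 6C₁ + 1, and define the integers

$$m=\frac{A-E}{a_N},\qquad c=n-F .$$

We check (7). The first hypothesis of the theorem gives c ≥ N² ≥ ν_N. The second hypothesis and (5) give

$$m\nu_N=\frac{6(A-E)}N\ge n\ge c .$$

In particular m ≥ 1. Finally,

$$m\nu_N\equiv ma_N=A-E\equiv n-F=c \pmod 2 .$$

So there is a block B₀ of level N with −χ = m·a_N and with c cusps. Apply Proposition 7, with the graph H_j, to B₀ and the graphs of Y_{p₁},…,Y_{p_k}. The resulting surface has −χ = m·a_N + E = A, and it has c + F = n cusps. Its genus is therefore g, and its systole is at least 4 arccosh(N/2). ∎

**Remark.** Hua's theorem is needed only to make the loss in Theorem 1 bounded. Suppose N = 2^e ≥ 8. For 1 ≤ i ≤ e choose N_i = 2^i 3^{b_i} ∈ [N,3N] with b_i ≥ 1. Then a_{N_i} = N_i³/18 is an odd multiple of 4·8^{i−1}. So the numbers j + Σ c_i a_{N_i}, with 1 ≤ j ≤ 4 and 12 ≤ c_i ≤ 19, cover all residues modulo a_N = 8^e/16. Used in place of Lemma 8, this proves Theorem 4 for such N with O(log N) in place of K. That suffices for Theorem 1 with an error O(log log g).

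## 5. Filling cusps

**Lemma 9.** Let M be a finite-area hyperbolic surface with n ≥ 1 cusps and systole s. For h < 2 sinh(s/4), the closed horoball neighbourhoods of the cusps with boundary length h are embedded and pairwise disjoint. In particular, 2n sinh(s/4) ≤ area(M).

*Proof.* Take two distinct parabolic fixed points. After conjugation they are ∞ and 0, and their stabilizers are generated by

$$\begin{pmatrix}1&x\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\x&1\end{pmatrix}$$

with the same x > 0. The corresponding horoballs are {Im z ≥ x/h} and a Euclidean disc of diameter h/x tangent to ℝ at 0. They are disjoint if h < x.

The product of the two generators is hyperbolic, with trace 2 + x² ≥ 2 cosh(s/2). Hence x ≥ 2 sinh(s/4). The last assertion follows because each neighbourhood has area h. ∎

*Proof of Proposition 5.* Let m < n, and let M have signature (g,n) and systole s = sys(g,n). By enlarging C, we may assume that s exceeds any given absolute constant. Put h = sinh(s/4), and define r and κ by

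$$2\pi\cosh r=h,\qquad \kappa=\tanh r .$$

Then r = s/4 + O(1).

*The filled surface.* Remove n − m of the horoball neighbourhoods of boundary length h. Replace each by a disc of radius r/κ in the plane of constant curvature −κ². The boundary of this disc has length 2π sinh(r)/κ = h and geodesic curvature κ coth r = 1. Both agree with those of the horocycle.

The resulting metric σ therefore has, in isothermal coordinates, a density λ that is C¹ and piecewise smooth. It satisfies Δ log λ ≥ κ²λ² in the sense of distributions. Its conformal class contains a complete hyperbolic metric, which defines a surface M′ of signature (g,m). The Ahlfors–Schwarz lemma applies to such densities [Ah], [He], and gives

$$\operatorname{length}_{M'}\ \ge\ \kappa\,\operatorname{length}_\sigma . \tag{8}$$

*Comparing a disc with a horoball.* Take two boundary points of an inserted disc, with central angle 2φ, where 0 < φ ≤ π/2. Their distance in the disc is (2/κ) arcsinh(sinh r sin φ). Their distance in the removed horoball neighbourhood is 2 arcsinh(φ cosh r). We claim that for large r,

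$$\operatorname{arcsinh}(\varphi\cosh r)\le\Big(1+\frac2r\Big)\operatorname{arcsinh}(\sinh r\sin\varphi). \tag{9}$$

Put u = sinh r sin φ and μ = φ coth r / sin φ ≥ 1. The left side of (9) is arcsinh(μu).

- If φ ≤ 1/r, then μ ≤ 1 + 2/r, and arcsinh(μu) ≤ μ arcsinh u.
- If φ ≥ 1/r, then arcsinh u ≥ r/2 and log μ ≤ 1, and arcsinh(μu) ≤ arcsinh u + log μ.

In both cases (9) follows.

*Conclusion.* Let γ be a closed curve in M′ that is neither contractible nor peripheral. After an arbitrarily small perturbation, it meets the inserted discs in finitely many arcs. Replace each arc by a shortest path with the same endpoints in the removed horoball neighbourhood.

Identify M topologically with M′ minus the centres of the discs. The new curve lies in M and is homotopic to γ in M′. So it is neither contractible nor peripheral in M, and its length is at least s. By (8) and (9),

$$\operatorname{sys}(M')\ge\frac{s\tanh r}{1+2/r}.$$

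Since r = s/4 + O(1), the right side is s − O(1). ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Fix η ∈ (0,1] with Kη² ≤ 1, and put

$$n'=\max\{n,\lceil g^{2/3}\rceil\},\qquad N=\lfloor \eta g/n'\rfloor .$$

The minimum in the statement equals 4 log(g/n′) + O(1). If N < 6, this is bounded above, and there is nothing to prove.

Suppose N ≥ 6. Since N ≤ ηg^{1/3}, we have

$$KN^2\le g^{2/3}\le n',\qquad Nn'+KN^3\le 2g\le 6(2g-2+n').$$

Theorem 4 gives sys(g,n′) ≥ 4 arccosh(N/2) ≥ 4 log(g/n′) − O(1). Proposition 5 gives sys(g,n) ≥ sys(g,n′) − O(1). ∎

*Proof of Theorem 2.* Put d = 6(2g − 2 + n)/n. In the given range,

$$12\le d\le \frac{18g}{n},\qquad d=\frac{12g}{n}\Big(1+O\Big(\frac ng\Big)\Big).$$

The upper bound (2) reads

$$\operatorname{sys}(g,n)\le4\operatorname{arccosh}(d/2)=4\log\frac{12g}n+O\Big(\frac ng\Big).$$

If Kd²/n > 1/4, then g²/n³ ≫ 1, and the required lower bound follows from Theorem 1.

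Otherwise put N = ⌊d − Kd³/n⌋, so that N ≥ ⌊3d/4⌋ ≥ 9. Then

$$KN^2\le Kd^2\le n,\qquad Nn+KN^3\le dn=6(2g-2+n).$$

Theorem 4 gives

$$\operatorname{sys}(g,n)\ge4\operatorname{arccosh}\frac N2=4\operatorname{arccosh}\frac d2-O\Big(\frac{d-N}{d}\Big).$$

Finally, (d − N)/d ≤ 1/d + Kd²/n ≪ n/g + g²/n³. ∎

## 7. Adding a cusp

The case n = 0 of Theorem 3 is in [BMP]. Fix n with 1 ≤ n ≤ 9. In this section, o(1) refers to g → ∞.

Let M = Γ\ℍ have signature (g,n) and systole s = sys(g,n). For a parabolic fixed point ξ, let T_ξ generate its stabilizer. Let h_ξ(z) be the length of the closed horocycle through the image of z in ⟨T_ξ⟩\ℍ. Equivalently,

$$h_\xi(z)=2\sinh\big(\operatorname{dist}(z,T_\xi z)/2\big).$$

For measurable Φ ≥ 0, unfolding at each cusp gives

$$\int_M\sum_\xi \Phi(h_\xi(z))\,dA(z)=n\int_0^\infty\Phi(t)\,dt . \tag{10}$$

Fanoni and Parlier [FP] proved that sys(g,n) ≤ 2 log g + O(1) uniformly in n. For bounded n we need a specific constant.

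**Lemma 10.** s ≤ 2 log(4g) + o(1).

*Proof.* Put t₁ = max{1, 2 sinh(s/2)}. By Lemma 9, log t₁ = O(log g). By (10), the set of points of M at which every h_ξ is at least 1 has area at least area(M) − n.

Apply (10) with Φ(t) = 1/t on [1,t₁] and Φ = 0 elsewhere. Averaging over that set gives a point z with

$$\sum_{\xi:\ h_\xi(z)\le t_1}\frac1{h_\xi(z)}\le\frac{n\log t_1}{\operatorname{area}(M)-n}=o(1).$$

For each ξ in this sum, the Dirichlet domain of ⟨T_ξ⟩ centred at z is bounded by two geodesics at distance arcsinh(h_ξ(z)/2) from z. Each subtends at z an angle 2 arctan(2/h_ξ(z)) ≤ 4/h_ξ(z). Remove all the corresponding sectors from the open disc of radius s/2 about z. Their total angle is o(1).

Every nontrivial element of Γ outside these cyclic groups moves z by at least s. So what remains of the disc lies in the Dirichlet domain of Γ centred at z. Hence

$$(2\pi-o(1))\big(\cosh(s/2)-1\big)\le2\pi(2g-2+n),$$

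which proves the lemma. ∎

*Proof of Theorem 3.* Put t₀ = 4π(g−1)/n, so that nt₀ < area(M). By (10), there is a point p ∈ M at whose lifts every h_ξ is at least t₀.

Let M′ be M∖{p} with its complete hyperbolic metric. Let γ be a shortest closed geodesic of M′. It is simple, as on every finite-area surface other than the thrice-punctured sphere. We show that its length exceeds s.

By the Schwarz lemma, the metric of M′ is strictly larger than that of M. So we are done if γ is neither contractible nor peripheral in M. Otherwise, since γ is a simple closed geodesic of M′, it bounds a disc containing p and exactly one cusp of M.

Lift this disc to the cover ⟨T_ξ⟩\ℍ ≅ 𝔻∖{0} associated with that cusp, where 𝔻 is the unit disc. We obtain a Jordan curve γ̃ enclosing 0 and a lift a of p. After a rotation, a = tanh ρ for some ρ > 0. The horocycle through a has length 2π/log coth ρ ≥ t₀. Hence ρ → ∞ and

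$$\pi e^{2\rho}\ge(1-o(1))\,t_0 . \tag{11}$$

By the Schwarz lemma, the pulled-back metric of M′ dominates the complete hyperbolic metrics of both 𝔻∖{0} and 𝔻∖{a}.

Let β be the perpendicular bisector of 0 and a in the Poincaré metric of 𝔻. It lies at distance ρ from 0. So on β,

$$|z|\ge\tanh(\rho/2),\qquad|\arg z|\le\omega:=\arctan(1/\sinh\rho).$$

Uniformize 𝔻∖{0} by z = e^{iw}, with w ∈ ℍ. The interval (−1,0) lifts to the vertical lines Re w ∈ π + 2πℤ. A lift of a point of β has height at most log coth(ρ/2), and horizontal distance at least π − ω from these lines. Therefore the distance in 𝔻∖{0} from β to (−1,0) is at least

$$b:=\operatorname{arcsinh}\frac{\pi-\omega}{\log\coth(\rho/2)}=\rho+\log\pi+o(1).$$

Reflecting in β shows that the distance in 𝔻∖{a} from β to (a,1) is also at least b.

The curve γ̃ encloses 0 and a, so it meets both (−1,0) and (a,1). These intervals lie on opposite sides of β. Thus γ̃ splits into four arcs, each joining β to one of the two intervals. By (11),

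$$\operatorname{length}_{M'}(\gamma)\ge4b\ge2\log(\pi t_0)-o(1)=2\log\frac{4\pi^2g}{n}-o(1).$$

Since n ≤ 9 < π², Lemma 10 shows that this exceeds s for large g. Hence sys(g,n+1) ≥ sys(M′) > sys(g,n). ∎

It is asked in [BMP] how long sys(g,n) keeps increasing with n. For large g, Theorem 3 shows that it increases at least up to n = 10. Theorem 1 and (2) show that it stops by n = O(g^{2/3}), since sys(g,n) < sys(g,0) once n/g^{2/3} exceeds a large constant. We leave the true threshold open.
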